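\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\K}{{\mathcal K}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\re}{{\rm Re}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Cayley Cones with Arbitrarily Small Links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A conical Cayley form in eight dimensions is closed precisely when its link carries a nearly parallel $G_2$-structure. The link is then Einstein with ${\rm Ric}=6g$, and so has diameter at most $\pi$. We show that there is no bound in the opposite direction. There are closed simply connected nearly parallel $G_2$-manifolds of arbitrarily small diameter, and hence with arbitrarily large first eigenvalue of the Laplacian. This disproves a conjecture of Collins, Jafferis, Vafa, Xu and Yau on Einstein manifolds. It also gives smooth supersymmetric ${\rm AdS}_4$ solutions of eleven-dimensional supergravity with arbitrarily large separation of scales. The new manifolds have no Killing vector fields, and their cones have holonomy ${\rm Spin}(7)$.

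We start from a circle bundle over a six-dimensional nil-orbifold whose singular set has codimension three and no self-intersections. We complete the bundle by gluing in families of Atiyah--Hitchin manifolds, and then deform the resulting 3-form to an exact solution.
\end{abstract}

\section{Introduction}

A Cayley form on an 8-dimensional manifold is a 4-form $\Phi$ whose stabiliser at every point is ${\rm Spin}(7)$. It determines a metric, which is Ricci-flat when $d\Phi=0$. Krasnov \cite{Krasnov} built a family of action functionals for $\Phi$ from the exterior derivative, and showed that one of them describes Einstein metrics with an arbitrary cosmological constant. He asked for a better understanding of the critical points, and singled out 3-forms in seven dimensions for further study. Here we construct new solutions on cones, where closed Cayley forms, the cosmological constant and 3-forms in seven dimensions all meet.

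Let $M$ be a closed 7-manifold with a $G_2$-structure $\varphi\in\Lambda^3(M)$, and let $\psi=\star\varphi$. Then
\begin{equation}\label{cone}
\Phi=r^3dr\wedge\varphi+r^4\psi
\end{equation}
is a Cayley form on $(0,\infty)\times M$. It is closed if and only if
\begin{equation}\label{np}
d\varphi=4\psi .
\end{equation}
This is the Euler--Lagrange equation of the action $\int_M(\frac12\varphi\wedge d\varphi-12v_\varphi)$, where $v_\varphi$ is the volume form, see \cite{Hitchin,Krasnov7}. Its solutions are called nearly parallel. They are Einstein with ${\rm Ric}=6g$ \cite{Bar,FKMS}, and each gives a supersymmetric solution ${\rm AdS}_4\times M$ of eleven-dimensional supergravity \cite{DNP}.

Our question is whether the cosmological constant fixes the size of $M$. Myers' theorem bounds the diameter from above. Collins, Jafferis, Vafa, Xu and Yau \cite{CJVXY} conjectured that the diameter of a closed Einstein $n$-manifold with ${\rm Ric}=(n-1)g$ is also bounded from below by a positive constant depending only on $n$. Equivalently, the first non-zero eigenvalue $\lambda_1$ of the Laplacian should be bounded from above. In physics $\lambda_1$ is the squared mass of the lightest massive graviton, and the question is the problem of scale separation, see also \cite{LPV}. We answer it as follows.

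\begin{theorem}\label{main}
There is a constant $C$ with the following property. For every sufficiently small $\ep>0$ there is a closed connected 7-manifold $M_\ep$ with a smooth solution of \eqref{np} such that
\[
C^{-1}\ep\le{\rm diam}(M_\ep)\le C\ep,\qquad |\pi_1(M_\ep)|\le C .
\]
In particular, the universal covers $\widetilde M_\ep$ are closed simply connected Einstein manifolds with ${\rm Ric}=6g$ whose diameters tend to zero.
\end{theorem}

Thus the conjecture fails in dimension seven, even in the presence of a Killing spinor. The next proposition shows that the separation of scales extends to differential forms.

\begin{proposition}\label{spectrum}
On $M_\ep$ and $\widetilde M_\ep$ we have $\lambda_1\ge C^{-1}\ep^{-2}$. The Hodge Laplacian of $M_\ep$, acting on forms of all degrees, has at most $16$ eigenvalues below $C^{-1}\ep^{-2}$, counted with multiplicity.
\end{proposition}

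The solutions are of a new kind. To our knowledge, every closed nearly parallel manifold found so far is covered by one that is homogeneous, Sasaki--Einstein or squashed 3-Sasakian, see \cite{FKMS}. All of these have continuous symmetries.

\begin{proposition}\label{holonomy}
The manifold $\widetilde M_\ep$ has no non-zero Killing vector fields, and $b_3(\widetilde M_\ep)\ge3$. The closed Cayley form \eqref{cone} on the cone over $\widetilde M_\ep$ has holonomy equal to ${\rm Spin}(7)$.
\end{proposition}

Since their torsion vanishes, these cones solve the field equations of every action in \cite{Krasnov} with zero cosmological constant. The form $r^{-4}\Phi$ descends to the closed 8-manifold $S^1\times M_\ep$, where its torsion component $T_{48}$ vanishes. It is thus an absolute minimum of $\int|T_{48}|^2$, the functional obtained from that family at the degenerate coupling $\kappa=1$.

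The construction involves three length scales. Rescale so that the equation becomes $d\varphi=\ep\psi$. Away from a small set, and up to a finite quotient, $M_\ep$ is a circle bundle over a $T^2$-bundle over $T^4$. The circle, the $T^2$ and the $T^4$ have sizes $\ep^3$, $\ep$ and $1$. A 3-form with constant coefficients would solve the equation if the curvature of the circle bundle were a certain 2-form, but this 2-form is not closed. Its exterior derivative has to be supplied, on average, by monopole singularities along 3-dimensional submanifolds. The required monopoles have negative mass, and the Atiyah--Hitchin manifold provides a smooth core for them.

The averaged solution comes from string theory. It is the type IIA background on the Iwasawa manifold with smeared orientifold planes studied in \cite{Caviezel}, which is related by duality to the vacua of \cite{DGKT}. Cribiori, Junghans, Van Hemelryck, Van Riet and Wrase \cite{Cribiori} found its scale-separated regime, computed the first correction due to localised sources, and proposed that it lifts to a purely geometric solution in eleven dimensions. Van Hemelryck \cite{VH} described the lift in terms of $G_2$-structures. These calculations are perturbative. They do not extend to the orientifold planes or their intersections, and they do not produce a closed manifold.

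The identification of an isolated orientifold plane with the Atiyah--Hitchin manifold is also known in physics \cite{Sen}, and Foscolo \cite{Foscolo} used it to construct collapsing metrics on K3. On the analytic side we borrow from the gluing theory of torsion-free $G_2$-structures \cite{Joyce,JK}, and in particular we adapt Joyce's gauge-fixing. What we add is a configuration in which the sources are disjoint, a circle bundle that can be completed smoothly along all of them, and a proof that there is an exact solution. For other recent constructions of positive Einstein metrics, in dimension four, see \cite{Ozuch,LiSun}.

Several questions remain. Our results say nothing about the conjecture of \cite{CJVXY} for Sasaki--Einstein manifolds, or in dimensions four to six. The supergravity solutions are classical, and we make no claim about quantum corrections.

\section{The averaged equations}

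This section contains the finite-dimensional part of the problem.

\subsection{Basic algebra}

We write $e^{ij}=e^i\wedge e^j$, and so on. The standard $G_2$ 3-form is
\begin{equation}\label{std}
e^{127}+e^{347}+e^{567}+e^{135}-e^{146}-e^{236}-e^{245},
\end{equation}
with volume form $e^{1\ldots7}$. We need the following facts about an arbitrary $G_2$-structure, all of which are in \cite{Bryant}. The map $\Theta:\varphi\mapsto\psi$ satisfies
\begin{equation}\label{Theta}
\Theta(\varphi+\chi)=\psi+\star\left(\tfrac43\pi_1+\pi_7-\pi_{27}\right)\chi+O(|\chi|^2).
\end{equation}
Here $\star\Lambda^3_1$ is spanned by $\psi$, and $\star\Lambda^3_7=\{X\wedge\varphi:X\in\Lambda^1\}$. For $\eta\in\Lambda^1$ and $\tau\in\Lambda^2_{14}$,
\begin{equation}\label{two-forms}
(i_\eta\varphi)\wedge\varphi=2\eta\wedge\psi,\quad (i_\eta\varphi)\wedge\psi=3\star\eta,\quad
\tau\wedge\varphi=-\star\tau,\quad \tau\wedge\psi=0 .
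\end{equation}
Finally, there are forms $\tau_0\in\Lambda^0$, $\tau_1\in\Lambda^1$, $\tau_2\in\Lambda^2_{14}$ and $\tau_3\in\Lambda^3_{27}$ such that
\begin{equation}\label{torsion}
d\varphi=\tau_0\psi+3\tau_1\wedge\varphi+\star\tau_3,\qquad d\psi=4\tau_1\wedge\psi+\tau_2\wedge\varphi .
\end{equation}

\subsection{Invariant forms}

Denote the seven terms of \eqref{std}, with their signs, by $\varphi_1,\ldots,\varphi_7$, and put $\psi_I=\star\varphi_I$. Let $r_0,r_1,r_2,r_3$ reverse those $e^i$ whose indices lie in
\begin{equation}\label{signs}
\{2,4,6,7\},\qquad\{2,3,5,7\},\qquad\{1,4,5,7\},\qquad\{1,3,6,7\}
\end{equation}
respectively. The forms fixed by all four sign changes make up the 16-dimensional space
\[
\K={\rm span}\{1,\ \varphi_I,\ \psi_I,\ e^{1\ldots7}\}.
\]
It contains no forms of degree $1,2,5$ or $6$.

For $t\in\R^7$ near ${\bf 1}=(1,\ldots,1)$ we put $\varphi(t)=\sum t_I\varphi_I$. This form is obtained from \eqref{std} by multiplying the $e^i$ by positive constants that depend smoothly on $t$. Each index occurs in three terms of \eqref{std}, so the dual form is
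\[
\psi(t)=(t_1\cdots t_7)^{1/3}\sum t_I^{-1}\psi_I .
\]

\subsection{A non-degenerate solution}

Let $d_0$ be the antiderivation that annihilates $e^1,\ldots,e^4$ and satisfies
\begin{equation}\label{d0}
d_0e^5=e^{13}-e^{24},\qquad d_0e^6=-e^{14}-e^{23},\qquad d_0e^7=-\tfrac32e^{12}-\tfrac32e^{34}+\tfrac52e^{56}.
\end{equation}
Note that $d_0^2e^7\ne0$. Since $d_0$ commutes with the sign changes, it preserves $\K$. In particular $d_0\psi(t)=0$.

\begin{proposition}\label{averaged}
The map $E(t)=d_0\varphi(t)-\psi(t)$, with values in ${\rm span}\{\psi_I\}$, vanishes at $t={\bf 1}$ and is a local diffeomorphism there.
\end{proposition}

\begin{proof}
Substituting \eqref{d0} gives $d_0\varphi_I=\sum_JW_{IJ}\psi_J$, where $W$ is the symmetric matrix with non-zero entries
\[
W_{12}=\tfrac52,\qquad W_{13}=W_{23}=-\tfrac32,\qquad W_{34}=W_{35}=W_{36}=W_{37}=1 .
\]
Every row sums to $1$, so $E({\bf 1})=0$. The derivative of $E$ at ${\bf 1}$ is $W+{\mathbb I}-\frac13{\bf 1}{\bf 1}^T$, which has eigenvalue $-\frac13$ on ${\bf 1}$. On ${\bf 1}^\perp$ the eigenvalues of $W$ are $4,-\frac52,-\frac52,0,0,0$, and none of these is $-1$.
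\end{proof}

From now on $t$ ranges over a fixed small closed ball about ${\bf 1}$, and $\ep$ is small. All constants are independent of $t$ and $\ep$.

\section{The nilmanifold and the circle bundle}

We now realise the first two equations in \eqref{d0} exactly, and the third on average.

\subsection{Four involutions of a torus}

Let $T=\R^4/(2\Z)^4$, with coordinates $x_1,y_1,x_2,y_2$, and put $p_j=dx_j$, $q_j=dy_j$. We define four involutions, each of which changes two of the coordinates:
\begin{align*}
r_0&:(y_1,y_2)\mapsto(-y_1,-y_2), & r_1&:(y_1,x_2)\mapsto(1-y_1,1-x_2),\\
r_3&:(x_1,x_2)\mapsto(-x_1,-x_2), & r_2&:(x_1,y_2)\mapsto(1-x_1,1-y_2).
\end{align*}
They generate a group $G=\Z_2^4$ that preserves the orientation of $T$. Let $\sgn:G\to\{\pm1\}$ be the character with $\sgn(r_a)=-1$ for all $a$. The fixed set $S_a$ of $r_a$ consists of four parallel 2-tori. The sets
\[
D_p=S_0\cup S_3,\qquad D_q=S_1\cup S_2
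\]
are disjoint and $G$-invariant.

We use two complex structures on $T$, which induce the same orientation. The first has coordinates $x_1+ix_2,\ y_2+iy_1$, and the second has coordinates $y_2+ix_1,\ x_2+iy_1$. Their K\"ahler forms are
\[
\sigma_p=p_1\wedge p_2-q_1\wedge q_2,\qquad \sigma_q=-p_1\wedge q_2-q_1\wedge p_2 .
\]
For the first structure, $D_p$ is a divisor Poincar\'e dual to $\sigma_p$, the maps $r_0,r_3$ are holomorphic, and $r_1,r_2$ are anti-holomorphic. For the second, $D_q$ is a divisor dual to $\sigma_q$, and the roles of the two pairs of maps are exchanged.

\subsection{The nilmanifold}

Give ${\cal O}(D_p)$ and ${\cal O}(D_q)$ Hermitian metrics with Chern forms $\sigma_p$ and $\sigma_q$. Let $N\to T$ be the fibre product of their unit circle bundles. We denote the connection forms by $p_3,q_3$, normalised so that the circles have period one and
\[
dp_3=\sigma_p,\qquad dq_3=\sigma_q .
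\]
Thus $N$ is a nilmanifold with invariant coframe $p_j,q_j$. We orient it by $v_N=\bigwedge_jp_j\wedge q_j$, and put $\Omega=\bigwedge_j(p_j+iq_j)$. Then
\begin{equation}\label{ReO}
\re\Omega=p_3\wedge\sigma_p+q_3\wedge\sigma_q,\qquad d\,\re\Omega=4\,p_1\wedge q_1\wedge p_2\wedge q_2 .
\end{equation}

Let $\vartheta_p,\vartheta_q\in\R/\Z$ be the fibre angles measured from the canonical sections of the two line bundles. They are defined away from $D_p$ and $D_q$ respectively. Each $r_a$ has a linear or anti-linear lift to each line bundle that fixes the canonical section. These lifts are isometric, because they are involutions and the metrics are unique up to scale. We multiply some of them by $-1$, so that
\begin{equation}\label{lift}
\begin{aligned}
r_0(\vartheta_p,\vartheta_q)&=(\vartheta_p+\tfrac12,\,-\vartheta_q), &\qquad r_1(\vartheta_p,\vartheta_q)&=(-\vartheta_p,\,\vartheta_q+\tfrac12),\\
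r_3(\vartheta_p,\vartheta_q)&=(\vartheta_p+\tfrac12,\,\tfrac12-\vartheta_q), & r_2(\vartheta_p,\vartheta_q)&=(\tfrac12-\vartheta_p,\,\vartheta_q+\tfrac12).
\end{aligned}
\end{equation}
This defines an action of $G$ on $N$. It transforms $(p_1,q_1,p_2,q_2,p_3,q_3)$ in the same way as \eqref{signs} transforms $(e^1,\ldots,e^6)$. In particular, $G$ preserves $\re\Omega$, and $\sgn$ is the orientation character of $N$.

\begin{proposition}
The fixed sets $\Sigma_a\subset N$ of the $r_a$ are pairwise disjoint 3-manifolds. The group $G$ acts freely on the complement $N^\circ$ of $\Sigma=\bigcup\Sigma_a$, and $G/\langle r_a\rangle$ acts freely on $\Sigma_a$.
\end{proposition}

\begin{proof}
Near $S_0$ the divisor $D_p$ has local defining functions that are odd under $r_0$. The lift of $r_0$ fixing the canonical section therefore acts by $-1$ on ${\cal O}(D_p)|_{S_0}$, and the lift in \eqref{lift} acts trivially there. The other involutions are treated in the same way, and we obtain
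\begin{align*}
\Sigma_0&=\{\vartheta_q\in\tfrac12\Z\}\ \text{over }S_0, &\Sigma_1&=\{\vartheta_p\in\tfrac12\Z\}\ \text{over }S_1,\\
\Sigma_3&=\{\vartheta_q\in\tfrac14+\tfrac12\Z\}\ \text{over }S_3, &\Sigma_2&=\{\vartheta_p\in\tfrac14+\tfrac12\Z\}\ \text{over }S_2 .
\end{align*}
It remains to show that a product of two or more distinct generators has no fixed points. If it contains one of $r_0,r_3$ and one of $r_1,r_2$, then it translates a coordinate of $T$ by $1$. The fixed points of $r_0r_3$ in $T$ lie in $D_p$, where $\vartheta_q$ is defined, and $r_0r_3$ shifts $\vartheta_q$ by $\frac12$. The case of $r_1r_2$ is the same.
\end{proof}

\subsection{Coordinates near the fixed sets}\label{sec:coord}

For $a=0,1,2,3$, multiply the three forms $p_j+iq_j$ by $(1,1,1)$, $(1,i,-i)$, $(i,1,-i)$ and $(i,-i,1)$ respectively, and call the results $\alpha_j+i\beta_j$. This changes neither $\Omega$ nor $\sum p_j\wedge q_j$. The involution $r_a$ fixes the $\alpha_j$ and reverses the $\beta_j$. A general $g\in G$ acts on the $\beta_j$ by a diagonal sign matrix $R_g$ of determinant $\sgn(g)$, and on the $\alpha_j$ by $\sgn(g)R_g\in{\rm SO}(3)$.

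We orient $\Sigma_a$ by $\alpha_{123}=\re\Omega|_{\Sigma_a}$, and its normal bundle by $\beta_{123}$. For every $a$ we have $\beta_{123}\wedge\alpha_{123}=v_N$.

Let $v_1,v_2$ be the linear coordinates near $S_a$ that vanish on $S_a$ and satisfy $dv_j=\beta_j$. We write $v_1+iv_2=se^{i\xi}$ and work over the set $s<\frac14$. Parallel transport along radial segments retracts this part of $N$ onto $N|_{S_a}$. There we measure the angle $v_3\in\R/\frac12\Z$ from $\Sigma_a$ along the circle dual to $\beta_3$. When $v_3$ is small, rotating back through this angle gives a projection ${\rm pr}$ to $\Sigma_a$.

The map $({\rm pr},v)$ identifies a tube about $\Sigma_a$ with the product of $\Sigma_a$ and a ball in $\R^3$, and $g$ acts on $v$ by $R_g$. We have ${\rm pr}^*\alpha_j=\alpha_j$ for $j=1,2$, and
\begin{equation}\label{coord}
dv_3-\beta_3\ \text{ and }\ {\rm pr}^*\alpha_3-\alpha_3\ \text{ are smooth 1-forms on the base that vanish at points of }S_a .
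\end{equation}

\subsection{The circle bundle}

A form will be called twisted if it changes sign under every $r_a$. A twisted circle bundle is a principal $\R/\Z$-bundle with a lift of the action of $G$ in which every $r_a$ inverts the circle action. Over a $G$-invariant open set $U\subset N^\circ$, such bundles form the group $H^2(U/G;\tilde\Z)$, where $\tilde\Z$ is the orientation sheaf. They admit twisted connections $\theta$, and every closed twisted 2-form cohomologous to $d\theta$ is the curvature of such a connection. By the flux we mean the integral of $d\theta$ over a small sphere linking $\Sigma$, oriented using $\beta_{123}$.

The quotient by $G$ of a punctured tube about $\Sigma_a$ retracts onto an $\R P^2$-bundle over $\Sigma_a/G$. The groups $H^k(\R P^2;\tilde\Z)$ are $0,\Z_2,\Z$ for $k=0,1,2$. The Serre spectral sequence therefore gives two facts about the punctured tube.
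\begin{enumerate}
\item[(T1)] Closed twisted 1-forms are exact, and so are closed twisted 2-forms with zero flux.
\item[(T2)] A twisted circle bundle with zero flux has trivial square.
\end{enumerate}

Let $P\to S^2$ be the bundle of unoriented tangent lines, with its natural action of ${\rm O}(3)$. It is the square of the unit tangent bundle. We orient its fibres so that its flux is $-4$. Its pull-back by $v/|v|$ is a twisted circle bundle on each punctured tube.

\begin{proposition}\label{bundle}
There is a twisted circle bundle $L\to N^\circ$ with flux $-2$ around every component of $\Sigma$. For any such $L$, the restriction of $L^2$ to each punctured tube is isomorphic to the pull-back of $P$.
\end{proposition}

\begin{proof}
The second statement follows from (T2). For the first, we construct a $G$-invariant integral 4-chain in $N$ with boundary $2\Sigma$.

Consider the four sections of $N$ over $T\setminus(D_p\cup D_q)$ given by $(\vartheta_p,\vartheta_q)=(b,b')$ with $b,b'\in\{0,\frac12\}$. Their closures are semi-analytic, and we orient them as $T$ is oriented. By \eqref{lift} their sum $K_0$ is $G$-invariant.

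As we go once around $D_p$, the canonical section of ${\cal O}(D_p)$ turns once around the fibre, while the other canonical section stays non-zero. Hence the boundary of the section $(b,b')$ consists of the set $\{\vartheta_q=b'\}$ over $D_p$ and the set $\{\vartheta_p=b\}$ over $D_q$, each with multiplicity one. The two complex structures induce the same orientation on $T$. Up to a common sign, these two sets are therefore oriented by $p_3\wedge\sigma_p$ and $q_3\wedge\sigma_q$. Since $\sigma_q$ vanishes on $D_p$ and $\sigma_p$ vanishes on $D_q$, both orientations are given by $\re\Omega$. Changing the sign of $K_0$ if necessary, we get
\[
\partial K_0=2(\Sigma_0+\Sigma_1+\Sigma_2'+\Sigma_3'),
\]
where $\Sigma_3'$ is the set $\{\vartheta_q\in\frac12\Z\}$ over $S_3$, and $\Sigma_2'$ is the set $\{\vartheta_p\in\frac12\Z\}$ over $S_2$.

Now rotate $\Sigma_3'$ in the $\vartheta_q$ direction through $+\frac14$, and also through $-\frac14$. The sum of the two chains swept out has boundary $2\Sigma_3-2\Sigma_3'$. It is $G$-invariant, because $G$ preserves the oriented cycle $\Sigma_3'$ and permutes the two rotations. We do the same for $\Sigma_2'$, and add the results to $K_0$. This gives an invariant chain $K$ with $\partial K=2\Sigma$.

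The chain $K$ descends to a locally finite cycle in the manifold $N^\circ/G$. Its Poincar\'e dual in $H^2(N^\circ/G;\tilde\Z)$ takes the same value $\pm2$ on all the linking spheres. We let $L$ be the corresponding bundle or its inverse.
\end{proof}

\subsection{The connection}

Fix a closed 2-form $\mu$ on $(\R^2\times\R/\frac12\Z)\setminus\{0\}$ with flux one out of the origin. After adding an exact form and averaging, we may assume that $\mu=\frac1\pi d\xi\wedge dv_3$ for $s\ge1$, and that $R^*\mu=(\det R)\mu$ for all diagonal sign matrices $R$. Let $\zeta_0(s)$ be a cut-off function equal to $1$ for $s\le\frac18$ and to $0$ for $s\ge\frac15$. In the coordinates near $S_a$ we define
\[
\mu_a=\zeta_0(s)\,(v_1/\ep,\ v_2/\ep,\ v_3)^*\mu .
\]
This is a twisted 2-form on $N\setminus\Sigma_a$. Its derivative $d\mu_a=\frac1\pi d\zeta_0\wedge d\xi\wedge dv_3$ is smooth on $N$, independent of $\ep$, and invariant under the principal $T^2$-action.

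\begin{proposition}\label{connection}
For every small $\ep$, the bundle $L$ can be chosen so that $Y=L^2$ has a twisted connection $\theta$ with
\begin{equation}\label{curv}
d\theta=n_1\,p_1\wedge q_1+n_2\,p_2\wedge q_2+8\,p_3\wedge q_3+\gamma_0-4\sum_a\mu_a .
\end{equation}
Here the $n_j$ are real numbers with $|n_j+\frac{24}5\ep^{-2}|\le32$. The form $\gamma_0$ is smooth on $N$, $T^2$-invariant and independent of $\ep$, and has no $p_3\wedge q_3$ component.
\end{proposition}

\begin{proof}
Start with any $L$ as in Proposition \ref{bundle}. By (T1) there is a twisted connection $\theta'$ on $L^2$ whose curvature equals $-4\mu_a$ near each $\Sigma_a$. Then $\gamma'=d\theta'+4\sum\mu_a$ extends smoothly to $N$, and $d\gamma'=4\sum d\mu_a$. The right-hand side does not depend on $\ep$. Averaging one such $\gamma'$ over $T^2$, we obtain a fixed twisted $T^2$-invariant form $\gamma$ with $d\gamma=4\sum d\mu_a$.

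Since $d\gamma$ has no terms containing $p_3\wedge q_3$, the coefficient of $p_3\wedge q_3$ in $\gamma$ is a constant $m$. To find it we integrate against $\re\Omega$. The form $d\mu_a$ is divisible by $\beta_1\wedge\beta_2$, so it pairs only with the term $\alpha_{123}$. There is one component of $S_a$ per unit of transverse area, and $\int\frac1\pi d\zeta_0\wedge d\xi=-2$ around each. Hence $\int_Nd\mu_a\wedge\re\Omega=-2\int_Nv_N$. Using \eqref{ReO},
\[
-32\int_Nv_N=\int_Nd\gamma\wedge\re\Omega=-\int_N\gamma\wedge d\,\re\Omega=-4m\int_Nv_N .
\]
So $m=8$, and we put $\gamma_0=\gamma-8\,p_3\wedge q_3$.

For each $\ep$ the form $\gamma'-\gamma$ is closed and twisted. By Nomizu's theorem \cite{Nomizu}, the cohomology of $N$ is computed by the forms with constant coefficients. The twisted 2-forms among these are spanned by the $p_j\wedge q_j$, and the closed ones by those with $j=1,2$. After changing the connection we thus have \eqref{curv} for some real $n_1,n_2$.

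Finally, for $j=1,2$ the form $p_j\wedge q_j$ is integral, so it is the curvature of a circle bundle $L_j$ over $N$. The product $\bigotimes_{g\in G}(g^*L_j)^{\sgn(g)}$ is a twisted bundle with zero flux and curvature $16\,p_j\wedge q_j$. Multiplying $L$ by its powers changes $n_j$ by any multiple of $32$.
\end{proof}

The sign of $m$ is essential. It agrees with the sign of the last coefficient in \eqref{d0} precisely because the flux is negative.

\section{The approximate solution}

We now complete $Y/G$ to a closed manifold and give it a $G_2$-structure that nearly solves $d\varphi=\ep\psi$.

\subsection{The Atiyah--Hitchin manifold}

We use the following facts from \cite{AH,GM}, see also \cite{Foscolo}. The Atiyah--Hitchin manifold $A$ is a complete hyperk\"ahler 4-manifold. It has an isometric action of ${\rm SO}(3)$ under which the K\"ahler forms $\omega_1,\omega_2,\omega_3$ transform as a vector. One orbit, the core, is an $\R P^2$, and $A$ is a plane bundle over it. The other orbits are copies of $P/\{\pm1\}$, where $-1\in{\rm O}(3)$. The group $\pi_1(A)=\Z_2$ is generated by a fibre of $P\to S^2$.

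The double cover of the end of $A$ is equivariantly identified with the pull-back of $P$ to the exterior of a ball in $\R^3$. Let $z_j$ be the coordinates on $\R^3$, and let $\theta_0$ be the invariant connection on $P$, with period one and flux $-4$. If $A$ is scaled so that the fibres have length $l$ at infinity, then
\begin{equation}\label{AH}
\omega_j\sim l\,\theta_0\wedge dz_j+\Big(1-\frac{l}{\pi|z|}\Big)dz_{j+1}\wedge dz_{j+2},
\end{equation}
with indices taken modulo $3$. The error decays exponentially in $|z|/l$, with all derivatives. The right-hand side of \eqref{AH} is closed because the flux is $-4$. The curvature of $A$ is $O(|z|^{-3})$.

We also need the fact that $A$ has no non-zero $L^2$ harmonic 2-forms. By \cite{HHM}, their space is the second real cohomology of the compactification obtained by collapsing the fibres at infinity, and this compactification is $S^4$.

\begin{proposition}\label{ASD}
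A closed anti-self-dual 2-form $\sigma$ on $A$ that tends to zero at infinity vanishes.
\end{proposition}

\begin{proof}
Closed anti-self-dual forms satisfy the refined Kato inequality $|\nabla\sigma|^2\ge\frac32|d|\sigma||^2$ \cite{Seaman}. With $\Delta={\rm tr}\nabla^2$, the Weitzenb\"ock formula then gives $\Delta|\sigma|^{1/2}\ge-C|z|^{-3}$ on the end, wherever $\sigma\ne0$. On the other hand, for large $|z|$ the function $\Delta|z|^{-0.9}$ is bounded above by a negative multiple of $|z|^{-2.9}$. The maximum principle gives $|\sigma|^{1/2}\le C|z|^{-0.9}$. Since $A$ has cubic volume growth, $\sigma$ is in $L^2$, and so it vanishes.
\end{proof}

\subsection{The outer structure}

On $Y$ we introduce the coframe
\[
(e^1,\ldots,e^7)=(p_1,\ q_1,\ p_2,\ q_2,\ \ep p_3,\ \ep q_3,\ \ell\theta),\qquad \ell=\tfrac5{16}\ep^3 .
\]
The group $G$ acts on it by \eqref{signs}. Hence the forms in $\K$, and in particular $\varphi(t)$, descend to $Y/G$.

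Let $\rho$ be the distance to $\Sigma$ in the metric $\sum_{i\le6}(e^i)^2$ on $N$. For a tensor $u$ and a positive function $f$, we write $u=O(f)$ if $\rho^k|\nabla^ku|\le C_kf$ for all $k\ge0$.

Fix any $c>0$, and consider the region $\rho\ge c\ep/2$. There $\gamma_0=O(\ep^{-1})$, because each of its terms contains at most one of $p_3,q_3$. The form $\mu_a$ is $O(\ep^{-1}s^{-1})$ where $s\ge\ep$, and $O(\ep^{-2})$ where $s\le\ep$. Since $\rho\le s+\ep$, we have $\mu_a=O(\ep^{-1}\rho^{-1})$ in both cases. Multiplying \eqref{curv} by $\ell$, we conclude that in this region
\begin{equation}\label{structure}
de^i=\ep\,d_0e^i\quad(i\le6),\qquad de^7=\ep\,d_0e^7+O(\ep^2/\rho).
\end{equation}

\subsection{The inner structure}

The orthonormal coframe of $\varphi(t)$ consists of constant multiples of the $\alpha_j$, the $\beta_j$ and $\theta$. Let $\hat\alpha_j$, $z_j$ and $l\theta$ be the same multiples of ${\rm pr}^*\alpha_j$, $v_j$ and $\theta$. Then $l$ is comparable to $\ell$, and $d\hat\alpha_j=O(\ep)$. We fix $c$ so small that the tubes $|z|\le4c\ep$ about the components of $\Sigma$ are embedded and disjoint.

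On $\Sigma_a\times A$ we put
\[
\varphi_{\rm in}=\hat\alpha_{123}-\sum_j\hat\alpha_j\wedge\omega_j .
\]
This $G_2$-structure induces the product metric, and
\begin{equation}\label{inner}
d\varphi_{\rm in}=O(\ep),\qquad d\Theta(\varphi_{\rm in})=O(\ep).
\end{equation}
Here $\rho$ is taken to be $\ell$ plus the distance to the core, which is comparable to the previous $\rho$ where both are used. We let $g\in G$ act on $A$ by the rotation $\sgn(g)R_g$. Then $G/\langle r_a\rangle$ acts freely on $\Sigma_a\times A$ and preserves $\varphi_{\rm in}$.

\subsection{Gluing}

We join the two structures along the shells $c\ep\le|z|\le2c\ep$.

\begin{proposition}\label{match}
Over each shell there is a $G$-equivariant isomorphism of $Y$ with the pull-back of $P$ by $z/|z|$, depending smoothly on $t$, under which $\varphi(t)-\varphi_{\rm in}=O(\ep^2)$.
\end{proposition}

\begin{proof}
The maps $z/|z|$ and $v/|v|$ are equivariantly homotopic, so Proposition \ref{bundle} provides a smooth family of isomorphisms. We compare the curvatures by writing
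\[
d\theta-d\theta_0=(d\theta+4\mu_a)-(4\mu_a+d\theta_0).
\]
By \eqref{curv}, the first bracket is a smooth closed form on the whole tube, and its $k$-th derivatives are bounded by $C_k\ep^{-2-k}$. Its restriction to $\Sigma_a$ vanishes, because it is odd under $r_a$. Integration along the radii of the tube gives it a twisted primitive that is $O(\ep^{-1})$.

The second bracket is the pull-back by $z/\ep$ of a closed form on a fixed shell in $\R^3$. That form has zero flux and does not depend on $\ep$. So this bracket also has a twisted primitive that is $O(\ep^{-1})$.

By (T1), the form $\theta-\theta_0$ differs from the difference of these primitives by the differential of a twisted function, and this function is unique. We use it as a gauge transformation, after which $\theta-\theta_0=O(\ep^{-1})$. Thus $l(\theta-\theta_0)=O(\ep^2)$.

The 1-forms in \eqref{coord} are $O(\ep)$ on the shell, and the rescaling multiplies them by a further factor comparable to $\ep$. Writing \eqref{std} in the coframe of Section \ref{sec:coord}, we obtain
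\[
\varphi(t)=\hat\alpha_{123}-\sum_j\hat\alpha_j\wedge(l\,\theta_0\wedge dz_j+dz_{j+1}\wedge dz_{j+2})+O(\ep^2).
\]
The result follows from \eqref{AH}, since $l/|z|=O(\ep^2)$.
\end{proof}

We remove the sets $|z|<c\ep$ from $Y/G$, and glue in the parts $|z|\le2c\ep$ of the manifolds $(\Sigma_a\times A)/(G/\langle r_a\rangle)$, including their cores. This gives a closed connected 7-manifold $M$. Let $\zeta$ be a fixed smooth function of $|z|/\ep$ that increases from $0$ to $1$ inside the shell, and put
\[
\tilde\varphi=\zeta\,\varphi(t)+(1-\zeta)\varphi_{\rm in},\qquad\tilde\psi=\Theta(\tilde\varphi).
\]
For fixed $\ep$ these data form a smooth family over the ball of parameters $t$, so we may regard $M$ as independent of $t$. We denote the metric of $\tilde\varphi$ by $\tilde g$. Its diameter is bounded above and below by positive constants, and its curvature is $O(\rho^{-2})$. Also $C^{-1}\ell\le\rho\le C$.

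\begin{proposition}\label{error}
On all of $M$,
\[
d\tilde\varphi-\ep\tilde\psi=\ep\,\zeta E(t)+O(\ep^2/\rho),\qquad d\tilde\psi=O(\ep^2/\rho).
\]
\end{proposition}

\begin{proof}
Outside the tubes this follows from \eqref{structure} and $d_0\psi(t)=0$. On the shells and inside them, every term is $O(\ep)$ by \eqref{inner} and Proposition \ref{match}. There $\rho\le C\ep$, so that $\ep\le C\ep^2/\rho$.
\end{proof}

\section{Linearised theory}

The purpose of this section is to show that $D=d+d^*$, defined by $\tilde g$, is uniformly invertible modulo $\K$.

\subsection{Weighted norms}

Pull back $\tilde g$ by the exponential map to a ball in $T_xM$ whose radius is a small fixed multiple of $\rho(x)$. After rescaling by $\rho(x)^{-1}$ these balls have uniformly bounded geometry. We let $|u|_{C^{k,1/2}(x)}$ be the H\"older norm, on the rescaled ball, of the components of $u$ in a radially parallel $\tilde g$-orthonormal frame. We put
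\[
\|u\|=\sup_x\rho(x)^{1/2}|u|_{C^{1,1/2}(x)},\qquad \|u\|'=\sup_x\rho(x)^{3/2}|u|_{C^{0,1/2}(x)} .
\]
Then $\|u\|'+\|\nabla u\|'\le C\|u\|$ and $|u|\le C\ep^{-3/2}\|u\|$. The interior Schauder estimate gives
\begin{equation}\label{schauder}
\|u\|\le C\big(\|Du\|'+\sup\rho^{1/2}|u|\big).
\end{equation}
We also define $\Pi u\in\K$ by
\[
\langle\Pi u,k\rangle=\frac1{{\rm Vol}(M)}\int_M\langle u,\zeta k\rangle\qquad\text{for all }k\in\K,
\]
where $\K$ has the inner product given by $\varphi(t)$. Note that $\Pi$ vanishes on 1-forms.

\subsection{The estimate}

\begin{proposition}\label{apriori}
For small $\ep$, every differential form $u$ on $M$ satisfies $\|u\|\le C(\|Du\|'+|\Pi u|)$.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{schauder} there are $\ep_i\to0$, convergent parameters $t_i$, forms $u_i$ and points $x_i$ such that, with $\rho_i=\rho(x_i)$,
\[
\|u_i\|\le C,\qquad\rho_i^{1/2}|u_i(x_i)|=1,\qquad\|Du_i\|'\to0,\qquad\Pi u_i\to0 .
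\]
We divide lengths by $\rho_i$, multiply the orthonormal components of $u_i$ by $\rho_i^{1/2}$, and pass to subsequences. In each of the two cases below we obtain a non-zero limit $u$ with $Du=0$, and show that this is impossible.

\emph{Case 1: $\rho_i/\ell_i$ is bounded.} The injectivity radius of $\Sigma_a$ is comparable to $\ep$, which is much larger than $\ell$. The limit is therefore a form on $\R^3\times A$, and it tends to zero at infinity in $A$, uniformly over $\R^3$.

Write $u=u'+u''$, where $u''$ is the component in $\Lambda^*\R^3\otimes\Lambda^2_-A$. This splitting is parallel. Since $A$ is hyperk\"ahler, the Hodge Laplacian acts on $u'$ as $\nabla^*\nabla$, so $|u'|^2$ is subharmonic. After translating along $\R^3$ and taking a limit, we may suppose that it attains its supremum. It is then constant, and hence zero.

So $u=u''$. The part of $Du$ of odd degree along $A$ is now the result of applying the operator $D$ of $A$ to $u$. Every component of $u$ therefore restricts to a closed anti-self-dual form on each copy of $A$. By Proposition \ref{ASD}, $u=0$.

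\emph{Case 2: $\rho_i/\ell_i\to\infty$.} Away from the cores, $M$ is the quotient by $G$ of a circle bundle over an open subset of $N$. We lift $u_i$ to this bundle. We use the coframe of $\varphi(t)$ in the outer part, and $\hat\alpha_j,dz_j,l\theta_0$ in the inner part. These coframes agree up to $O(\ep^2)$ on the shells, and are asymptotically orthonormal. Their structure functions are $O(\ep+\ell/\rho^2)$, and so tend to zero after rescaling.

The rescaled manifolds $N$ converge in the pointed Gromov--Hausdorff sense to a flat manifold $Z$, which is given by the following table.
\[
\begin{array}{c|cccc}
\text{scale} & \rho_i\ll\ep_i & \rho_i\sim\ep_i & \ep_i\ll\rho_i\ll1 & \rho_i\sim1\\ \hline
Z & \R^6 & \R^4\times T^2 & \R^4 & T
\end{array}
\]
The set $\Sigma$ converges to a non-empty finite union $Z'$ of affine submanifolds. Their codimension is three in the first two columns and two in the last two.

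The components of $u_i$ converge in $C^1$ on the exponential charts away from $Z'$. The circle fibres shrink to points, and in the last two columns so do the $T^2$ fibres. The limit is constant in these directions. It is thus a non-zero function $u:Z\setminus Z'\to\Lambda^*\R^7$ that solves the constant coefficient equation $Du=0$ and satisfies
\[
|u|\le C\,{\rm dist}(\cdot,Z')^{-1/2}.
\]
Cutting off a test form at distance $\delta$ from $Z'$ produces an error of at most $C\delta^{-1}\delta^{3/2}$, which tends to zero with $\delta$. Hence $Du=0$ holds weakly on $Z$, and the components of $u$ are smooth harmonic functions.

If $Z$ is non-compact, the mean of $|u|$ over a ball of radius $R$ in its universal cover is at most $CR^{-1/2}$. The mean value property gives $u=0$. If $Z=T$, then $u$ is constant. It is $G$-invariant, so it lies in $\K$. Dominated convergence and $\Pi u_i\to0$ again give $u=0$.
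\end{proof}

\subsection{The inverse}

\begin{proposition}\label{inverse}
Let $\ep$ be small. For every form $F$ with $\|F\|'<\infty$ there is a unique pair $(u,k)$ with $k\in\K$ and
\[
Du+\zeta k=F,\qquad\Pi u=0 .
\]
It satisfies $\|u\|+|k|\le C\|F\|'$. If $F$ has even degree, then $u$ is odd and $k$ is even. Moreover, every form $u$ with $\Pi u=0$ satisfies
\begin{equation}\label{gap}
\|u\|_{L^2}\le C\|Du\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
The shells and their interiors occupy a fraction at most $C\ep^2$ of the volume of $M$. Hence $|\Pi(\zeta k)|\ge\frac12|k|$. For a unit element $k'\in\K$, the form $D(\zeta k')$ is bounded by $C\ep$ outside the tubes, by \eqref{structure}, and by $C\ep^{-1}$ on the shells. On its support $|u|\le C\ep^{-1/2}\|u\|$. Integration by parts gives $|\Pi Du|\le C\ep^{1/2}\|u\|$. We also have $|\Pi F|\le C\|F\|'$, because ${\rm dist}(\cdot,D_p\cup D_q)^{-3/2}$ is integrable on $T$.

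Applying $\Pi$ to the equation, we get $|k|\le C(\|F\|'+\ep^{1/2}\|u\|)$. Together with Proposition \ref{apriori} this proves the bound on $(u,k)$. The map $(u,k)\mapsto(Du+\zeta k,\Pi u)$ is thus injective. It is Fredholm of index zero, and so it is bijective. The statement about parity follows from uniqueness.

For \eqref{gap}, note that $\ker\Pi$ is the $L^2$-orthogonal complement of $\zeta\K$. The compression of $D$ to this subspace is self-adjoint with compact resolvent. An eigenform with eigenvalue $\lambda$ is smooth and satisfies $Du+\zeta k=\lambda u$ for some $k\in\K$. The bound just proved gives $\|u\|\le C|\lambda|\,\|u\|$. Hence $|\lambda|\ge C^{-1}$, which implies \eqref{gap}.
\end{proof}

\section{The non-linear equation}

We now deform $\tilde\varphi$ to an exact solution. We first solve a gauge-fixed equation, and then show that a conformal rescaling of the solution is nearly parallel.

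\subsection{Gauge-fixing}

In this subsection and the next, the Hodge star and the projections are those of $\tilde\varphi$. Given a small 3-form $\chi$, put $\varphi=\tilde\varphi+\chi$. Define a function $f$ and a 1-form $X$, both linear in $\chi$, by
\[
f\tilde\psi+X\wedge\tilde\varphi=\star\left(\tfrac73\pi_1+2\pi_7\right)\chi .
\]
By \eqref{Theta},
\begin{equation}\label{hatpsi}
\hat\psi:=(1-f)\,\Theta(\varphi)-X\wedge\varphi=\tilde\psi-\star\chi+Q(\chi).
\end{equation}
In any $G_2$-frame of $\tilde\varphi$, the remainder $Q$ is a fixed smooth function that vanishes to second order at $\chi=0$. Since $\nabla\tilde\varphi=O(\ep)$, it follows that
\begin{equation}\label{Q}
\|Q(\chi)-Q(\chi')\|\le C\ep^{-3/2}\big(\|\chi\|+\|\chi'\|\big)\|\chi-\chi'\|
\end{equation}
whenever $\ep^{-3/2}(\|\chi\|+\|\chi'\|)$ is small.

\subsection{Solving the gauge-fixed equation}

\begin{proposition}\label{solve}
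For small $\ep$ there are a parameter $t$ and a smooth 3-form $\chi$ such that $\|\chi\|\le C\ep^2$ and $d\varphi=\ep\hat\psi$.
\end{proposition}

\begin{proof}
Put ${\cal E}=d\tilde\varphi-\ep\tilde\psi-\ep\zeta E(t)+\star d\tilde\psi$. By Proposition \ref{error}, $\|{\cal E}\|'\le C\ep^2$. We look for an odd form $u=u_1+\chi+u_5+u_7$ and an even element $k=k_0+k_4$ of $\K$, where subscripts denote degrees, such that
\begin{equation}\label{system}
Du+\zeta k=-{\cal E}-\ep\star\chi+\ep\,Q(\chi)-\star dQ(\chi),\qquad\Pi u=0 .
\end{equation}
On a ball $\|u\|\le C_1\ep^2$, the right-hand side is Lipschitz from $\|\cdot\|$ to $\|\cdot\|'$ with constant $C(\ep+C_1\ep^{1/2})$, by \eqref{Q}. Choose $C_1$ large and then $\ep$ small. Proposition \ref{inverse} and the contraction principle give a unique solution in this ball. It depends continuously on $t$, and $|k|\le C\ep^2$. Since $|\chi|\le C\ep^{1/2}$, the form $\varphi$ is a $G_2$-structure and \eqref{system} is a quasilinear elliptic system. Hence $u$ is smooth.

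On 3-forms $d^*=-\star d\,\star$. Using \eqref{hatpsi}, the components of \eqref{system} of degrees two and four are
\[
du_1+\star d\hat\psi=0,\qquad d\varphi-\ep\hat\psi+d^*u_5=\zeta\big(\ep E(t)-k_4(t)\big).
\]
We have $|k_4(t)|/\ep\le C\ep$. By Proposition \ref{averaged}, the continuous map $t\mapsto E^{-1}(k_4(t)/\ep)$ sends the ball of parameters into itself. We take $t$ to be a fixed point, which exists by Brouwer's theorem. The right-hand side of the second equation then vanishes.

In the first equation one term is exact and the other is coexact, so $d\hat\psi=0$. The second equation now shows that the coexact form $d^*u_5$ is closed. It therefore vanishes, and $d\varphi=\ep\hat\psi$.
\end{proof}

\subsection{Vanishing of the remaining torsion}

Put $\varphi'=(1-f)^3\varphi$, so that $\psi'=\Theta(\varphi')=(1-f)^4\Theta(\varphi)$. Proposition \ref{solve} becomes
\begin{equation}\label{eta}
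d\varphi'=\ep\psi'+\eta\wedge\varphi',\qquad\eta=3\,d\log(1-f)-\ep X .
\end{equation}
The metric $g'$ of $\varphi'$ satisfies $|g'-\tilde g|\le C\ep^{1/2}$.

\begin{proposition}\label{exact}
For small $\ep$ we have $\eta=0$, and so $d\varphi'=\ep\psi'$.
\end{proposition}

\begin{proof}
We use the metric $g'$ unless stated otherwise. By \eqref{torsion}, $d\psi'=\frac43\eta\wedge\psi'+\tau\wedge\varphi'$ for some $\tau\in\Lambda^2_{14}$. Differentiating \eqref{eta} gives
\[
d\eta\wedge\varphi'=-\tfrac\ep3\,\eta\wedge\psi'-\ep\,\tau\wedge\varphi' .
\]
By \eqref{two-forms}, this means that $d\eta=-\frac\ep6i_\eta\varphi'-\ep\tau$. Consequently
\begin{equation}\label{identities}
d\eta\wedge\psi'=-\tfrac\ep2\star\eta,\qquad d\eta\wedge d\psi'=\ep\left(|\tau|^2-\tfrac23|\eta|^2\right)v_{\varphi'} .
\end{equation}
The second form is exact, so $\|\tau\|_{L^2}^2=\frac23\|\eta\|^2_{L^2}$. It follows that
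\begin{equation}\label{deta}
\|d\eta\|_{L^2}\le C\ep\|\eta\|_{L^2},\qquad\int_M|d\eta\wedge d\psi'|\le\tfrac43\ep\|\eta\|_{L^2}^2 .
\end{equation}

Now write $X=dh+B$, where $B$ is coclosed with respect to $\tilde g$ and $h$ vanishes at some point. Then $DB=dX$ and $\Pi B=0$. Proposition \ref{apriori} gives $\|B\|\le C\ep^2$, and hence $|dh|\le C\ep^{1/2}$. Since the diameter is bounded, $|h|\le C\ep^{1/2}$. Thus
\[
\eta=dw-\ep B,\qquad w=3\log(1-f)-\ep h,\qquad|w|\le C\ep^{1/2}.
\]
By \eqref{gap} and \eqref{deta}, we also have $\|\ep B\|_{L^2}\le C\|d\eta\|_{L^2}\le C\ep\|\eta\|_{L^2}$. Using \eqref{identities} and Stokes' theorem, we obtain
\[
\tfrac\ep2\|\eta\|_{L^2}^2=-\int_M\eta\wedge d\eta\wedge\psi'
=\int_Mw\,d\eta\wedge d\psi'-\tfrac\ep2\langle\ep B,\eta\rangle_{L^2}\le C\ep^{3/2}\|\eta\|_{L^2}^2 .
\]
For small $\ep$ this forces $\eta=0$.
\end{proof}

\section{Properties of the solutions}

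Let $M_\ep$ be the manifold $M$ with the 3-form $(\ep/4)^3\varphi'$. By Proposition \ref{exact}, this form solves \eqref{np}. Its metric is $(\ep/4)^2g'$, so its diameter is comparable to $\ep$. It remains to verify the other statements of the introduction.

\subsection{The fundamental group}

The cores form a submanifold of codimension two in $M$, whose complement is a circle bundle over $N^\circ/G$. The group $\pi_1(M)$ is obtained from the fundamental group of this bundle by killing the meridians of the cores.

The fibre of the bundle generates a normal subgroup of $\pi_1(M)$. This subgroup has order at most two, because $\pi_1(A)=\Z_2$. Since the fibre generates $\pi_1(A)$, a meridian projects to the non-trivial loop in a linking $\R P^2$ in $N^\circ/G$. The quotient of $\pi_1(M)$ by the fibre is therefore $\pi_1(N^\circ/G)$ modulo these loops. This group does not depend on $\ep$, and it is finite by Myers' theorem.

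So $|\pi_1(M_\ep)|\le C$. The diameter of a connected $d$-fold cover is at most $2d$ times that of the base. This completes the proof of Theorem \ref{main}.

\subsection{The spectrum}

A closed manifold with non-negative Ricci curvature has $\lambda_1\ge\pi^2/{\rm diam}^2$ \cite{ZY}. This gives the first statement of Proposition \ref{spectrum}.

The inequality \eqref{gap} holds on a subspace of codimension $16$. By the min-max principle, the Hodge Laplacian of $\tilde g$ has at most $16$ eigenvalues below a fixed positive constant. A uniformly bi-Lipschitz change of metric multiplies each eigenvalue of the Hodge Laplacian by a factor bounded above and below \cite{Dodziuk}. The same conclusion therefore holds for $g'$, and rescaling gives the second statement.

\subsection{Absence of Killing vector fields}

We work with the metric $g'$, which has bounded diameter and ${\rm Ric}=\frac38\ep^2g'$. Let $U\subset M$ be the part lying over the points of $T$ at distance at least $\frac1{10}$ from $D_p\cup D_q$. It is connected, has bounded intrinsic diameter, and contains a definite fraction of the volume. Interior estimates for \eqref{system} show that $\chi=O(\ep^2)$ on $U$, with all derivatives. By \eqref{structure}, the curvature of $g'$ and the derivatives $\nabla e^i$ are then $O(\ep)$ on $U$.

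For each $a$, a half-circle $s=\frac18$, $v_3=0$ about a suitable point of $\Sigma_a$ lifts to a loop in $U$, along which the coframe changes by $r_a$. After adding a fibre if necessary, this loop is homotopic to a meridian, and so it is contractible in $M$. Let $\widetilde U$ be the preimage of $U$ in the universal cover. Through every point of $\widetilde U$ there are thus four loops in $\widetilde U$, of bounded length, that realise the four sign changes \eqref{signs}.

Suppose that $V$ is a Killing vector field on the universal cover, normalised so that $|V|^2$ has mean one. By Bochner's formula, $|\nabla V|^2$ has mean $\frac38\ep^2$. By the lower bound on $\lambda_1$, the mean of $(|V|-1)^2$ is at most $C\ep^2$. Hence there is a point of $\widetilde U$ at which $\frac12\le|V|\le2$ and $|\nabla V|\le C\ep$.

A Killing field satisfies $|\nabla^2V|\le C|{\rm Riem}||V|$. Integrating this along the four loops shows that the components of $V$ in the continued coframe change by at most $C\ep$. So $|r_aV-V|\le C\ep$ at our point, for all $a$. This is impossible for small $\ep$, because every $e^i$ is reversed by some $r_a$.

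\subsection{Holonomy and cohomology}

The cone over a closed simply connected nearly parallel $G_2$-manifold has holonomy ${\rm Spin}(7)$, ${\rm SU}(4)$, ${\rm Sp}(2)$ or $\{1\}$. In the last three cases the link is Sasakian \cite{Bar,FKMS}, and so it has a Killing vector field of unit length. We have just excluded this, so the holonomy is ${\rm Spin}(7)$.

Finally, the four monomials of $\re\Omega$ are $G$-invariant, and they have the same exterior derivative. Their differences define classes in $H^3(N/G;\R)$. Exactly one monomial is non-zero on each $\Sigma_a$, so the pairing of these classes with the four cycles $\Sigma_a$ has rank three. Collapsing the circle fibres and the core of each copy of $A$ gives a continuous map $M\to N/G$. The cycles $\Sigma_a$ lift through this map, as $\Sigma_a\times\{{\rm point}\}$. Hence $b_3(M)\ge3$, and the same holds for any finite cover. This completes the proof of Proposition \ref{holonomy}.

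\end{document}
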